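\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{A Limit Law for the Edge of Chaos and the Periodic Windows of the Mackey--Glass Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We return to the bifurcation diagram of the Mackey--Glass model in the time delay, whose periodic windows have been linked numerically to the onset of leukemia. We derive the diagram analytically when $\e=\log(\beta_0/\gamma)$ is small and the Hill exponent is $n=\e^{-\alpha}$, with $3/2<\alpha<5/2$. On a trapping region that captures all small initial populations, the return map converges in $C^1$ to $u\mapsto k\cos(\omega+u)$, where $k$ is an explicit function of the delay. Chaos sets in there at $\gamma\tau\sim\pi/\sqrt{(7/2-\alpha)\e}$. Beyond this edge lies an interval of delays, all of which have a horseshoe. Inside it, windows of any prescribed period recur at delays in the ratio $(\beta_0/\gamma)^{1+o(1)}$. The return map has no smooth invariant circle, so the edges of these windows are not a transition to smooth two-frequency motion. No computer assistance is used.
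\end{abstract}

\section{Introduction}

Almost fifty years ago Mackey and Glass \cite{MG} wrote down a delay equation for the number of circulating blood cells, and saw its oscillations become irregular as the delay grew. Argollo de Menezes and Zorzenon dos Santos \cite{AZ} computed its bifurcation diagram in the delay for one set of parameters. They found periodic windows inside the aperiodic range and placed the leukemic pattern at their edges. They also suggested, on evidence they regarded as inconclusive, that the motion there is quasi-periodic. Later numerical work has refined the diagram \cite{DH}.

Proofs have come slowly. Chaos was first established for specially built feedback functions \cite{HM,LW}. For the Mackey--Glass feedback itself, Krisztin \cite{K} found stable orbits of long period when the delay is fixed, production barely exceeds loss, and $n$ is large. Further periodic orbits were obtained in \cite{BKV,BKS,SZ}. Very recently H\'enot, Lessard and Mireles James \cite{HLM} gave a computer-assisted proof of chaos near the point $\beta_0/\gamma\approx2$, $n=9.65$, $\gamma\tau\approx1.827$. These works do not locate the transition to chaos on the delay axis, nor do they prove that windows occur inside a chaotic range.

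In this paper we do both, in an asymptotic range of parameters of the unmodified equation. We identify the limit of the return map and read from it the position of the edge of chaos, the periods and spacing of the windows, and the way in which they can end. It follows that chaos occurs for every ratio $\beta_0/\gamma>1$ close enough to $1$. The value $1$ is optimal, since for $\beta_0\le\gamma$ every population dies out.

We borrow three ideas. A steep feedback resets the state after an excursion above threshold \cite{K,BKV}. A long delay acts like a diffusion (see \cite{Ko}). A long relaxation leads to a one-dimensional singular limit with a rapidly turning phase \cite{WY,WO}. In \cite{K,BKV} the reset erases the past and produces stability. Our main step is to compute the small amount of memory that survives it.

Section 2 gives the biological picture, and section 3 introduces the model and its linear part. Section 4 states and proves the results. Section 5 contains our conclusions.

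\section{The Biological Motivation}

In periodic chronic myelocytic leukemia the leukocyte cycle is much longer than the maturation delay. The counts followed in \cite{Ga} peaked every 72 days, and they are modelled in \cite{MG,AZ} with a delay of about 20 days. Long cycles arise naturally as relaxation oscillations when production and loss nearly balance \cite{FM}. Our range of parameters idealizes that situation and is not fitted to patients.

The following picture guides the proof. One delay after the count crosses the feedback threshold, production stops and the count crashes. A short cohort of cells survives, is multiplied by $\beta_0/\gamma$ in each generation, and slowly spreads over the whole delay interval. When the count is back at the threshold, a faint ripple remains. The phase of the ripple changes the speed of the crossing, which changes the size of the next cohort. That in turn changes the duration of the next recovery, and so the next phase. Lengthening the delay by the factor $\beta_0/\gamma$ costs one more generation of recovery, which explains why the diagram nearly repeats.

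\section{The Model}

The density of circulating cells obeys
\[
P'(t)=\frac{\beta_0\theta^nP(t-\tau)}{\theta^n+P(t-\tau)^n}-\gamma P(t).
\]
We measure $P$ in units of $\theta$ and time in units of $1/\gamma$, so that from now on $\tau$ stands for $\gamma\tau$. With $r=\beta_0/\gamma=e^\e$,
\begin{equation}\label{mg}
x'(t)=-x(t)+f(x(t-\tau)),\qquad f(x)=rxH(x),\qquad H(x)=\frac1{1+x^n}.
\end{equation}
The state $x_t(s)=x(t+s)$ lies in $C[-\tau,0]$ with the maximum norm. For $x\ge0$ we have $0\le f\le r$, $|f'|\le Cn$ and $|f''|\le Cn^2$. We write $R(x)=rx-f(x)\ge0$.

Fix $0<\delta<1/2$ and $K>2\pi$. Throughout,
\[
n=\e^{-\alpha},\qquad \tfrac32+\delta\le\alpha\le\tfrac52-\delta,\qquad L=\log(1/\e).
\]
All estimates refer to $\e\to0$ and are uniform in $\alpha$, $\tau$ and the history. Constants $C$ may depend on $\delta$ and $K$. A quantity is \emph{negligible} if it is smaller than every power of $\e$. Examples are $e^{-L^2}$ and $e^{-n\e}$.

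The control parameter will be
\begin{equation}\label{k}
k(\tau)=\frac{8\pi^2\tau}{n\e^3}\,\log\Big(\frac{\tau}{n\e^2}\Big)\,\tau^{-2\pi^2/(\e\tau^2)} .
\end{equation}
Let $c\in(0,1)$ be an absolute constant, to be fixed in Lemma \ref{grow}. For $c\le\tau\sqrt\e\le4$,
\[
\log k=\Big(\frac72-\alpha-\frac{\pi^2}{\e\tau^2}\Big)L+O(\log L),\qquad
\frac{d\log k}{d\log\tau}=(1+o(1))\frac{2\pi^2L}{\e\tau^2}.
\]
Hence for each fixed $\kappa>0$ this range contains exactly one delay $\tau_\kappa$ with $k(\tau_\kappa)=\kappa$, and
\begin{equation}\label{tk}
\tau_\kappa=\frac{\pi\,(1+O(\log L/L))}{\sqrt{(7/2-\alpha)\e}},\qquad
\log\frac{\tau_{\kappa'}}{\tau_\kappa}\sim\frac{\log(\kappa'/\kappa)}{(7-2\alpha)L}.
\end{equation}
We consider $1\le\tau\le\tau_K$. The delay is \emph{short} if $\tau\sqrt\e<c$ and \emph{long} otherwise.

\paragraph{The linear part.}
Let $\bar x$ solve $\bar x'(t)=-\bar x(t)+r\bar x(t-\tau)$ with the same history $\psi$ as $x$. This equation preserves order, and $0\le x\le\bar x$ if $\psi\ge0$. The characteristic equation $1+\lambda=re^{-\lambda\tau}$ has one real root, $\lambda_0\sim\e/(\tau+1)$. The fundamental solution satisfies $0\le X(t)\le e^{\lambda_0t}$.

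Put $b=\tau(1+\lambda_0)$ and $1+\lambda=(1+\lambda_0)(1+\mu)$. There is one root $\lambda_j$ for each $j\in\mathbb Z$, given by
\begin{equation}\label{root}
b\mu_j+\operatorname{Log}(1+\mu_j)=2\pi ij .
\end{equation}
The classical residue expansion \cite[Ch.~4]{BC} gives, for $t>\tau$,
\begin{equation}\label{series}
\bar x(t)=\sum_j\frac{m_j(\psi)}{d_j}e^{\lambda_jt},\qquad
m_j(\psi)=\psi(0)+r\int_{-\tau}^0e^{-\lambda_j(s+\tau)}\psi(s)\,ds,
\end{equation}
where $d_j=1+\tau(1+\lambda_j)$.

Let $\rho_j=|1+\mu_j|=e^{(\lambda_0-\re\lambda_j)\tau}$. We have $\rho_j\ge1$, since $\rho_j<1$ would force $\re\mu_j>0$ and so $|1+\mu_j|>1$. Next, $|\arg(1+\mu_j)|\le2|\im\mu_j|$. If $\re\mu_j\ge-1$ this follows from $\rho_j\ge1$, and otherwise $|\im\mu_j|\ge e^{|\re\mu_j|}-|\re\mu_j|+1\ge2$. Thus \eqref{root} gives $|\im\mu_j|\ge2\pi|j|/(b+2)$. Since also
$\rho_j^2\ge1-(\rho_j^2-1)/b+(\im\mu_j)^2$, we obtain
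\[
\rho_j^2\ge1+j^2h^2,\qquad h=2\pi/(b+4).
\]
In particular $|d_j|\ge b\rho_j-1\ge d_0/C$ for $j\ne0$. Also $|m_j(\psi)|\le\rho_jm_0(|\psi|)$ and $|\lambda_j|\le C\rho_j$.

For $t\ge1/(20\lambda_0)$ the number $th^2/\tau$ is bounded below. Bernoulli's inequality, applied to powers of $(1+j^2h^2)/(1+p^2h^2)$, then yields
\begin{equation}\label{tail}
\sum_{|j|\ge p}\rho_j^{\,2-t/\tau}\le C(1+p^2h^2)^{-t/2\tau},\qquad p=1,2 .
\end{equation}
Put $\nu=\log(1+h^2)/2\tau\asymp\tau^{-3}$. For $p=1$ the right side is $Ce^{-\nu t}$. For $p=2$ and long delays it is at most $Ce^{-3.9\nu t}$.

\paragraph{The scales.}
The feedback switches off in a time of order $w=1/(n\lambda_0)=O(\e^\delta)$. For long delays we also have $\e/w=O(\e^\delta)$, and we set
\[
\Lambda=\log\frac w\e\asymp L,\qquad a=\frac{\e^2}{4\pi^2w\Lambda},\qquad\text{so that }\ \e^2\le a\le\e^{1+\delta}.
\]
For long delays, expansion of the characteristic equation gives $\lambda_0=\frac{\e}{\tau+1}(1+O(\tau^{-4}))$ and $\lambda_1-\lambda_0=\frac{2\pi i}{\tau+1}-\frac{2\pi^2}{\tau^3}+O(\tau^{-4})$. Consequently
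\begin{equation}\label{ratio}
\frac{\lambda_1}{\lambda_0}=1-\frac{2\pi^2}{\e\tau^2}+\frac{2\pi i}{\e}+O(1/\tau),\qquad
d_0^{-\nu/\lambda_0}\sim\tau^{-2\pi^2/(\e\tau^2)}\sim\frac{ka}2 .
\end{equation}

\section{Results}

Call a history $\phi\not\equiv0$ \emph{depleted} if $0\le\phi\le1/(2\tau+2)$. Write
\[
F_{\omega,k}(u)=k\cos(\omega+u).
\]

\begin{theorem}\label{main}
Let $\e$ be small and $1\le\tau\le\tau_K$. There is a closed convex set $B$, with interior in the hyperplane $\phi(0)=1$, on which \eqref{mg} has a compact $C^1$ return map $\Pi:B\to\operatorname{int}B$. The return time is $(1+o(1))(\tau+1)\log(\tau+1)/\e$, and every solution with a depleted history enters $B$.

For short delays $\Pi$ is a contraction. For long delays there are affine coordinates in which $B=\{|u|\le K+1,\ \|v\|\le1\}$ and
\begin{equation}\label{limit}
\Pi(u,v)=\big(F_{\omega(\tau),k(\tau)}(u),\,0\big)+o(1)\quad\text{in }C^1(B).
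\end{equation}
Here $k$ is given by \eqref{k}, and
\begin{equation}\label{om}
\omega=\frac{2\pi}\e\big(\log(\tau+1)+O(\e^{\delta/2})\big),\qquad
\frac{d\omega}{d\log\tau}=(1+o(1))\frac{2\pi}\e .
\end{equation}
\end{theorem}

A cycle of $\Pi$ of minimal period $q$ is a periodic solution with $q$ crashes per period. We call it stable if all its multipliers lie inside the unit circle. The solution is then exponentially orbitally stable \cite{HV}. A \emph{horseshoe on $N$ symbols} consists of $N$ disjoint closed subsets of $B$ such that every bi-infinite itinerary through them is realized by exactly one orbit, which depends continuously on the itinerary. It gives $\Pi$ topological entropy at least $\log N$.

The map $F_{\omega,k}$ is \emph{hyperbolic} if both critical values $\pm k$ converge to attracting cycles. Rempe-Gillen and van Strien \cite{RS} proved that such parameters $(\omega,k)$ form an open and dense set.

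\begin{theorem}\label{diag}
Fix $\kappa\in(0,1)$, an integer $Q\ge1$, and a hyperbolic parameter $(\omega_*,k_*)$ with $0<k_*<K$. There is $c'>0$ such that the following hold for all small $\e$. Angles are taken modulo $2\pi$.
\begin{enumerate}
\item[(a)] For $1\le\tau\le\tau_\kappa$, one stable periodic solution attracts $B$ and all depleted histories.
\item[(b)] For every $\tau\in[\tau_5,\tau_K]$, the map $\Pi$ has a horseshoe on $\lfloor(4k-1)/(2\pi)\rfloor-1\ge2$ symbols.
\item[(c)] Every interval $[\tau,r^2\tau]\subset[\tau_{2\pi},\tau_K]$ contains, for each $q\le Q$, a window of length at least $c'\e\tau$ on which $\Pi$ has a stable cycle of minimal period $q$.
\item[(d)] If $(\omega(\tau),k(\tau))$ is within $c'$ of $(\omega_*,k_*)$, the attracting cycles of $F_{\omega_*,k_*}$ continue to stable cycles of $\Pi$. These attract an open dense subset of $B$.
\item[(e)] If $(\omega(\tau),k(\tau))$ is within $c'$ of $(\pi/2,2\pi)$, then $\Pi$ has no stable cycle of period at most $Q$.
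\item[(f)] For $1\le\tau\le\tau_K$, every cycle of $\Pi$ has at most one multiplier of modulus $\ge1$, counted with multiplicity. No iterate of $\Pi$ maps a $C^1$ embedded circle in $B$ homeomorphically onto itself.
\end{enumerate}
\end{theorem}

Let $\tau_{\rm edge}$ be the infimum of the delays $\tau\ge1$ at which $\Pi$ has positive entropy. By (a), (b) and \eqref{tk},
\begin{equation}\label{edge}
\tau_{\rm edge}=\tau_1\,(1+O(1/L))\sim\frac{\pi}{\sqrt{(7/2-\alpha)\log(\beta_0/\gamma)}} .
\end{equation}
By \eqref{om}, one turn of $\omega$ multiplies the delay by $r^{1+o(1)}$, while $k$ changes only by $O(\e L)$. Each of the situations (c), (d) and (e) therefore recurs of the order of $1/(\e L)$ times. For $k$ slightly above $2\pi$, the windows of successive turns are separated by the gaps (e), so they are distinct. By (f), a cycle can lose stability only through a simple multiplier $+1$ or $-1$.

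\paragraph{The section.}
For short delays let
\[
B=\{\phi:\ \phi(0)=1,\ \|\phi-e^{\lambda_0\cdot}\|\le\e^{10}\}.
\]
For long delays let $Y$ be the space of real $y\in C[-\tau,0]$ with $m_0(y)=m_1(y)=0$. The spectral projections $\phi\mapsto m_j(\phi)e^{\lambda_j\cdot}/d_j$, $j=0,\pm1$, are uniformly bounded. Every $\phi$ with $\phi(0)=1$ has a unique representation
\begin{equation}\label{coord}
\phi(s)=e^{\lambda_0s}+a\im\big[z(e^{\lambda_1s}-e^{\lambda_0s})\big]+a^3\big[y(s)-y(0)e^{\lambda_0s}\big]
\end{equation}
with $z\in\mathbb C$ and $y\in Y$. We take $u=\re z$ and $v=(L^{-1}\im z,\,y)$, use maximum norms, and define $B$ as in Theorem \ref{main}.

In both cases every $\phi\in B$ satisfies
\begin{equation}\label{ramp}
n\log\bar x(t)=t/w+O\big(\e^\delta(1+|t|/w)\big),\qquad |t|\le\tau .
\end{equation}
For short delays this is immediate. For long ones it follows from $\bar x(t)-e^{\lambda_0t}=O(aL|t|/\tau+a^3)$, because $aL/\e$ and $na^3$ are $O(\e^\delta)$.

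\begin{lemma}[Crash]\label{crash}
Let $\phi\in B$ and $\eta=\e^{\delta/2}$. Then $x-\bar x$ is negligible on $[0,\tau-\eta]$, and $x^{-n}$ is negligible on $[\eta,\tau-\eta]$. The state $\psi=x_{5\tau/2}$ satisfies $0\le\psi\le3/4$ and $m_0(\psi)=1+O(\eta)$.
\end{lemma}

\begin{proof}
By \eqref{ramp}, $x^n$ and hence $R(x)$ are negligible on $[-\tau,-\eta]$. This gives the first claim, and \eqref{ramp} then gives the second.

We have $x(\tau-\eta)=1+O(\e)$ and $|x'|\le r$, and $f(x)$ is negligible on $[\eta,\tau-\eta]$. So, up to a negligible term,
\[
x(\tau+s)=(1+O(\eta))e^{-s},\qquad-\eta\le s\le\tau/2 .
\]
For $s\ge C\eta$ this is at most $1-\eta$, where $1-H$ is negligible. On $|s|\le\tau/2$ the production $f(x(\tau+s))$ therefore differs from $e^{-s}1_{s>0}$ by $O(\eta)$ in $L^1$. Integrating \eqref{mg} once more,
\[
x(2\tau+s)=e^{-\tau-s}+\max(s,0)e^{-s}+O(\eta)\le 2/e+O(\eta),\qquad|s|\le\tau/2 .
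\]
Finally $\psi(0)+\int\psi=x(3\tau/2)+\int_{\tau/2}^{3\tau/2}f(x)\,dt=1+O(\eta)$, and $m_0(\psi)$ is $1+O(\e)$ times this number.
\end{proof}

\begin{lemma}[Recovery]\label{grow}
Let $x$ have a history $\psi$ with $0\le\psi\le3/4$ and $0<m_0=m_0(\psi)\le3/2$. Put $T_0=\lambda_0^{-1}\log(d_0/m_0)$. Then
\begin{equation}\label{small}
e^{-\nu T_0}\le\e^{20}\ \text{ for short delays},\qquad e^{-\nu T_0}\le Ca\ \text{ for long delays}.
\end{equation}
The solution first reaches $1$ at a time $T=T_0+o(\tau)$, with $x'(T)\sim\lambda_0$. On $[0,T]$ the difference $x-\bar x$ and its time derivative are negligible. If $m_0\ge1/2$, so is its derivative with respect to $\psi$.
\end{lemma}

\begin{proof}
The number $\nu T_0$ is at least an absolute constant times $\log(\tau+1)/(\e\tau^2)$, which decreases with $\tau$. We fix $c$ so small that $\nu T_0\ge20L$ for all short delays. For long delays \eqref{small} follows from \eqref{ratio} and $k\le K$.

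By \eqref{series} and \eqref{tail}, for $t\ge t_0=1/(10\lambda_0)$,
\[
\bar x(t)=e^{\lambda_0(t-T_0)}(1+E(t)),\qquad|E|+|E'|\le Ce^{-\nu t}.
\]
For $|t-T_0|\le2\tau$ we have $E=o(\e)$ and $E'=o(\lambda_0)$. For long delays the second estimate is obtained by separating the terms $j=\pm1$, which gives $E'=O(a/\tau+a^{3.9})$.

We claim that $\bar x\le e^{-\e/10}$ up to time $T_0-\tau/4$. For $t\le t_0$, comparison gives $\bar x\le\frac34e^{\lambda_0(t+\tau)}\le0.9$. Afterwards $\log\bar x\le\lambda_0(t-T_0)+Ce^{-\nu t}$. This bound is convex in $t$, so it suffices to check the two ends. At $T_0-\tau/4$ it is at most $-\e/8+o(\e)$. At $t_0$ it equals $0.1-\log(d_0/m_0)+Ce^{-\nu t_0}$. If $\tau\le\e^{-1/4}$, this is at most $0.1-\log(4/3)+o(1)$. Otherwise it tends to $-\infty$. The claim follows.

Up to time $T_0-\tau/4$, both $R(x)/x^2$ and $R'(x)$ are therefore negligible. Now
\[
\bar x(t)-x(t)=\int_{-\tau}^{t-\tau}X(t-\tau-s)R(x(s))\,ds .
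\]
We have $\int\psi^2\le Cm_0$, and $x(s)\le m_0e^{\lambda_0s}\le C\tau$ for $0\le s\le T_0+\tau/2$. For $t\le T_0+\tau/2$ the integral is thus a negligible multiple of $\tau+\tau^2/\lambda_0$. The two differential equations show that $x'-\bar x'$ is negligible too. So $x(T_0)=1+o(\e)$ and $x'\sim\lambda_0$ for $|t-T_0|\le\tau/2$, which locates $T$.

If $m_0\ge1/2$, then $T$ and $e^{\lambda_0T}$ are bounded by powers of $1/\e$. The variational equation differs from the linear equation by the negligible coefficient $R'(x(t-\tau))$. Gronwall's inequality gives the last assertion.
\end{proof}

We define $\Pi(\phi)$ by applying Lemma \ref{grow} to the state $\psi$ of Lemma \ref{crash} and taking the state at time $T$. The crossing is transversal, and the semiflow is $C^1$ and compact after one delay \cite{HV}. So $\Pi$ is $C^1$ and compact, and the return time is as stated. Below, $\partial$ denotes the derivative along a unit tangent vector of $B$. Since $|f'|\le Cn$, we have $\partial x=O(n^3)$ during the crash.

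\begin{proof}[Proof of Theorem \ref{main} for short delays]
Count time from $\psi$. Lemma \ref{grow} gives $x(T+s)=e^{\lambda_0s}+O(\e^{20})$ for $-\tau\le s\le0$, so $\Pi(B)\subset\operatorname{int}B$. The same estimate applies to depleted histories, which have $m_0\le1$. Moreover,
\[
\partial\Pi(s)=\partial x(T+s)-\frac{x'(T+s)}{x'(T)}\,\partial x(T),\qquad
\frac{x'(T+s)}{x'(T)}=e^{\lambda_0s}+O(\e^{20}/\lambda_0).
\]
The term $j=0$ of $\partial x$ cancels up to this error. The other terms are $O(\e^{20}m_0(|\partial\psi|))$. Hence $\|\partial\Pi\|\le C\e^{20}\lambda_0^{-1}\tau n^3=o(1)$.
\end{proof}

For long delays we need to know how the surviving cohort depends on the crossing. Let $\ell=L^2$ and $\|W\|_*=\max_{|s|\le\ell}|W(s)|/(1+|s|/w)$. For $V\in C[-\ell,\ell]$ define
\[
g=f(e^{V/n}),\qquad\xi(s)=\int_{-\ell}^se^{\sigma-s}g(\sigma)\,d\sigma,\qquad G_V(s)=f(\xi(s))\quad(-1\le s\le\ell),
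\]
and put $G_V=0$ elsewhere.

\begin{lemma}[Memory of the crossing]\label{mem}
Let the delay be long and $\|V-s/w\|_*\le L^{-2}$. The derivative $\partial_WG$ of $G_V$ in the direction $W$ satisfies
\[
\int|\partial_WG|\,ds\le CwL\|W\|_*,\qquad
\int\partial_WG\,ds\sim-w\Lambda\quad\text{if }W(s)=s/w .
\]
\end{lemma}

\begin{proof}
Let $S=e^V/(1+e^V)$. Since $V/n=O(\lambda_0\ell+1/n)=o(\e)$, we have $g=(1+\e+o(\e))(1-S)$.

Let $J$ be the interval of points $s=w(p-\Lambda)$ with $|p|\le1$, so that $we^{s/w}=\e e^p$. For $\sigma\le0$, $V(\sigma)$ lies between the two lines $(1\pm L^{-2})\sigma/w\mp L^{-2}$. Integrating their exponentials and using $\Lambda\asymp L$, we find on $J$
\begin{equation}\label{J}
S(s)\sim\frac{\e e^p}w,\qquad
\int_{-\ell}^se^{\sigma-s}S\,d\sigma\sim\e e^p,\qquad
\int_{-\ell}^se^{\sigma-s}S\,\frac{|\sigma|}w\,d\sigma\sim\Lambda\e e^p .
\end{equation}
Hence, on $J$,
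\[
\xi=1+\e(1-e^p+o(1)),\qquad\xi'=g-\xi\sim-\e e^p/w .
\]
Between $-1$ and $J$, the same upper bound on $S$ gives $\xi\ge1+\e/2$. To the right of $J$ we have $S\ge\e/2w\gg\e$. There $g\le1-\e$, and $\xi$ stays below $1-\e$. So $H'(\xi)$ is negligible outside $J$, and along $J$ the function $H(\xi(s))$ increases from $o(1)$ to $1-o(1)$.

Let $\|W\|_*\le1$. Then
\[
\partial_W\xi(s)=\int_{-\ell}^se^{\sigma-s}g\,(1/n-S)\,W\,d\sigma .
\]
Everywhere $g\le2$ and $gS\le Ce^{-|\sigma|/2w}$, and $g\le Ce^{-\sigma/2w}$ for $\sigma\ge0$. So the term with $1/n$ is $O(\lambda_0e^{-s})$ and the term with $S$ is $O(we^{-s})$. This gives $\int_{-1}^\ell|\partial_W\xi|\le Cw$. On $J$, \eqref{J} and $\lambda_0=o(\e)$ give $\partial_W\xi/\xi'=O(wL)$, and $\partial_W\xi/\xi'\sim-w\Lambda$ when $W=s/w$.

Finally, $\partial_WG=rH(\xi)\partial_W\xi+r\xi H'(\xi)\partial_W\xi$. The first term is $O(w)$ in $L^1$. The second is negligible outside $J$, and on $J$ it equals
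\[
r\xi\,\frac{\partial_W\xi}{\xi'}\,\frac{d}{ds}H(\xi(s)).
\]
The last factor is positive and has integral $1-o(1)$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for long delays]
\emph{Step 1: the cohort.} Let $\phi\in B$, $V=n\log x$ on $[-\ell,\ell]$, and $G=G_V$. Lemma \ref{mem} applies, by \eqref{ramp} and Lemma \ref{crash}. We claim that $f(x(\tau+s))-G(s)$ is negligible for $|s|\le\tau/2$.
\begin{itemize}
\item For $s\le-1$, $x(\tau+s)^{-n}$ is negligible.
\item For $-1\le s\le\ell$, we have $x(\tau+s)=\xi(s)+e^{-\ell-s}x(\tau-\ell)$.
\item For $s\ge\ell$, $x(\tau+s)$ is $e^{1-s}x(\tau+1)$ plus an integral of negligible values of $f(x)$.
\end{itemize}
These errors, and $x-\bar x$ on $[-\ell,\ell]$, remain negligible after applying $\partial$. Indeed $\partial x$, $f'$ and $f''$ are bounded by powers of $1/\e$, while $R'(x)$ is negligible where $x^n$ is, and $f'(x)$ is negligible where $x^{-n}$ is.

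Up to such errors, $\zeta(s)=x(2\tau+s)$ solves $\zeta'+\zeta=G$ and vanishes at $s=\pm\tau/2$. Multiply by $e^{-\lambda_js}$, integrate, and use $r/(1+\lambda_j)=e^{\lambda_j\tau}$. With errors negligible in $C^1(B)$,
\begin{equation}\label{mj}
m_j(\psi)=e^{\lambda_j\tau/2}\hat G_j,\qquad\hat G_j=\int e^{-\lambda_js}G(s)\,ds,\qquad j=0,1 .
\end{equation}
Likewise $m_0(|\partial\psi|)\le C\int|\partial G|$ up to a negligible term. Lemma \ref{crash} gives $\hat G_0=1+O(\eta)$. Since $G\ge0$ and $|\lambda_1|\ell\to0$, also $\hat G_1=1+o(1)$.

\emph{Step 2: its dependence on $(u,v)$.} On $[-\ell,\ell]$ we have $\partial V=n\,\partial x/x$ and $x=1+o(1)$. By \eqref{coord}, the derivative of $\bar x$ with respect to $u$ is $a\im e^{\lambda_1s}=(1+o(1))2\pi as/\tau$. Its derivatives with respect to the two components of $v$ are $O(aL\ell|s|/\tau^2)$ and $O(a^3)$. Since $n/\tau\sim1/(\e w)$ and $na^2\e\to0$,
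\[
\partial V=\frac{2\pi a}{\e}\Big(\frac sw\,\partial u+o(1)\Big)=\frac{\e}{2\pi w\Lambda}\Big(\frac sw\,\partial u+o(1)\Big)
\]
in the norm $\|\cdot\|_*$. Lemma \ref{mem} now gives
\begin{equation}\label{dG}
\partial\hat G_0=-\frac\e{2\pi}\,\partial u+o(\e),\qquad m_0(|\partial\psi|)=O(\e).
\end{equation}

Let $M(\tau)$ be the value of $\hat G_0$ for $V=n\lambda_0s$. At $(u,v)=0$ the actual $V$ differs from this function negligibly. Integrating \eqref{dG}, we get $\hat G_0=M-\e u/2\pi+o(\e)$ on $B$. Define
\[
\omega(\tau)=\frac{2\pi}\e\log\frac{\tau+1}{M(\tau)}+\frac\pi2 .
\]
The number $M=1+O(\eta)$ depends on $\tau$ only through $\lambda_0$, and $d\log\lambda_0/d\log\tau=O(1)$. By Lemma \ref{mem}, $dM/d\log\tau=O(wL+\lambda_0\ell)=o(1)$. This proves \eqref{om}.

\emph{Step 3: the return.} Count time from $\psi$. By \eqref{series} and Lemma \ref{grow}, the coordinates $(z^+,y^+)$ of $\Pi(\phi)$ are, with errors negligible in $C^1(B)$,
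\begin{equation}\label{image}
z^+=\frac{2i}a\,\frac{m_1e^{\lambda_1T}}{d_1},\qquad
y^+(s)=a^{-3}\sum_{|j|\ge2}\frac{m_j}{d_j}e^{\lambda_j(T+s)} .
\end{equation}
Here $T+\tau/2=\lambda_0^{-1}\log(d_0/\hat G_0)+o(\tau)$. Also $d_1\sim d_0$ and $\log d_0=\log(\tau+1)+o(\e)$. From \eqref{mj} and \eqref{ratio},
\[
z^+=(1+o(1))\frac{2i}{a\,d_0}\Big(\frac{d_0}{\hat G_0}\Big)^{\lambda_1/\lambda_0}=ke^{i(\omega+u)}+o(1).
\]
By \eqref{dG}, \eqref{tail} and \eqref{small}, $\partial x(T)=-\e\,\partial u/2\pi+o(\e)$. Therefore
\[
\partial T=-\frac{\partial x(T)}{x'(T)}=\frac{\e\,\partial u}{2\pi\lambda_0}+o(\tau),\qquad
\partial z^+=z^+\Big(\frac{\partial m_1}{m_1}+\lambda_1\partial T\Big)=iz^+\partial u+o(1).
\]
The case $p=2$ of \eqref{tail} gives $y^+=O(a^{0.9})$ and $\partial y^+=O(\tau a^{0.9})=o(1)$. The remaining coordinate $L^{-1}\im z^+$ is $O(1/L)$ in $C^1$. This proves \eqref{limit}, and $k\le K$ gives $\Pi(B)\subset\operatorname{int}B$.

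For a depleted history, \eqref{image} holds with $m_0\le1$ and $|m_1|\le(1+o(1))m_0$. Then \eqref{ratio} gives $|z^+|\le k+o(1)$, and $y^+=o(1)$ as before. So the solution enters $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diag}]
Write $F=F_{\omega,k}$. For long delays $\Pi=(F+e_1,e_2)$, with $e_1,e_2\to0$ in $C^1$. For fixed $q$, $\Pi^q$ is then $C^1$-close to $(F^q,0)$. By the contraction principle, an attracting cycle of $F$ continues to a stable cycle of $\Pi$ with the same minimal period, for all nearby $(\omega,k)$ and all small $\e$.

(a) For long delays $\|D\Pi\|\le\kappa+o(1)<1$ on the convex set $B$. Short delays are covered by Theorem \ref{main}.

(b) Let $N=\lfloor(4k-1)/(2\pi)\rfloor-1$. The interval $I=[-k+\frac14,k-\frac14]$ contains $N+1$ consecutive critical points of $F$. Between them lie disjoint closed intervals $I_1,\dots,I_N$, each mapped onto $I$. Their distance from the ends of $I$ is bounded below, and on them $|F'|\ge\sqrt{k^2-(k-1/4)^2}>3/2$.

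Given an itinerary $(i_j)_{j\in\mathbb Z}$, consider sequences with $u_j\in I_{i_j}$ and $\|v_j\|\le1$, and the substitution
\[
u_j\mapsto(F|_{I_{i_j}})^{-1}\big(u_{j+1}-e_1(u_j,v_j)\big),\qquad v_j\mapsto e_2(u_{j-1},v_{j-1}).
\]
It preserves this set of sequences and contracts the supremum distance by $2/3+o(1)$. Its fixed point is the unique orbit with the given itinerary. Each entry involves only its neighbours, so itineraries that agree for $|j|\le p$ give initial points within $C(3/4)^p$.

(c) In the angle $\vartheta=\omega+u$, the map $F$ becomes $\vartheta\mapsto\omega+k\cos\vartheta$. For $\pi-k\le\omega\le k$ the inverse branch $\iota(\vartheta)=\arccos((\vartheta-\omega)/k)$ maps $[0,\pi]$ into itself. For interior $\omega$ its values lie in $(0,\pi)$. At $\omega=\pi-k$ it maps $[0,\pi)$ into $(0,\pi/2)$.

Between the two ends of this range, the continuous function $\omega+k-\iota^{q-1}(0)$ therefore gains more than $2k-2\pi\ge2\pi$. So it lies in $2\pi\mathbb Z$ for some interior $\omega$. At that parameter the critical angle $0$ has minimal period $q$, and $F$ has a superstable $q$-cycle.

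By compactness of $[2\pi,K]$, each $k$ has an arc of angles, of length bounded below, on which the cycle continues to $\Pi$, uniformly for nearby $k$. On $[\tau,r^2\tau]$ the angle $\omega$ advances by $4\pi+o(1)$ at the rate \eqref{om}, and $k$ changes by $o(1)$. The claim follows.

For (d) and (e) we use two facts from \cite{MS}. Since $F$ has negative Schwarzian derivative, every non-repelling cycle attracts one of the critical values $\pm k$ (Singer). A compact forward invariant set with no critical point and only repelling cycles is uniformly expanding (Ma\~n\'e).

(d) Let $Z$ be the set of points of $[-K-1,K+1]$ that do not converge to an attracting cycle of $F=F_{\omega_*,k_*}$. By the two facts, $|(F^j)'|>3$ on a neighbourhood $U$ of $Z$, for some $j$. Points outside $U$ reach small trapping neighbourhoods of the attracting cycles in a bounded number of steps. This persists for $\Pi$ at nearby parameters. An orbit of $\Pi$ outside the basins therefore has $u\in U$ at all times.

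Over $U$, $D\Pi^j$ preserves the cone $\|\partial v\|\le|\partial u|$ and at least doubles $|\partial u|$ in it. Suppose that a segment parallel to the $u$-axis missed the basins. Its images would be graphs over $u$-intervals of unbounded length, which is impossible. The union of the basins is thus dense, and it is open.

(e) At this parameter $F(u)=-2\pi\sin u$. Both critical values map to the repelling fixed point $0$, so every cycle is repelling. If (e) failed, there would be stable cycles of some period $q\le Q$ along a sequence with $\e\to0$ and $(\omega,k)\to(\pi/2,2\pi)$. Their $u$-coordinates would accumulate at a fixed point of $F^q$, where $|(F^q)'|>1$. Then $D\Pi^q$ would preserve and expand the cone above, contradicting stability.

(f) For short delays $\Pi$ is a contraction. For long ones, $D\Pi$ is a bounded operator of rank at most one plus $o(1)$. An alternating bilinear form vanishes on the range of a rank-one operator. In both cases, pulling back by $D\Pi$ multiplies the norm of such a form by at most $1/2$.

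If a cycle had two multipliers of modulus $\ge1$, take the wedge product of corresponding generalized eigenfunctionals. Pulling back around the cycle would multiply it by a number of modulus $\ge1$, a contradiction.

Suppose that $\Pi^q$ maps a $C^1$ embedded circle $\Gamma$ homeomorphically onto itself. By compactness, some linear map of finite rank embeds $\Gamma$ in a Euclidean space. Pulling back from there gives a smooth one-form $\chi$, bounded together with $d\chi$, such that $\oint_\Gamma\chi\ne0$. Let $D\subset B$ be a cone over $\Gamma$. By Stokes' theorem,
\[
\Big|\oint_\Gamma\chi\Big|=\Big|\int_D(\Pi^{qj})^*d\chi\Big|=O(2^{-qj})\quad\text{as }j\to\infty,
\]
again a contradiction.
\end{proof}

\paragraph{The death rate.}
Theorem \ref{main} is uniform in the parameters, so it also describes the diagram in $\gamma$ considered in \cite{AZ}. Keep $\beta_0$, $n$ and the physical delay fixed. Then $d\log k/d\log\e\asymp L$, so lowering the death rate raises $k$. The angle $\omega$ is continuous in $\gamma$. By the first formula in \eqref{om}, it makes of the order of $1/\e$ turns while $k$ goes from $2\pi$ to $K$, and $k$ is nearly constant during each turn. The windows of Theorem \ref{diag}(c) recur that many times.

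\section{Conclusions}

When production nearly balances loss and the feedback is steep, the bifurcation diagram of the Mackey--Glass model near the edge of chaos is governed by the cosine family. The delay sweeps the phase of this family quickly and its amplitude slowly. This gives the law \eqref{edge} for the edge. It also proves that periodic windows lie in the midst of chaos, as seen numerically in \cite{AZ}: windows of every prescribed period recur at delays in the ratio $(\beta_0/\gamma)^{1+o(1)}$. A cycle can lose stability only through a real multiplier $\pm1$. In this range a vanishing Lyapunov exponent at the edge of a window does not signal an invariant circle.

The results are asymptotic and do not cover the values $n=10$, $\beta_0/\gamma=2$ of \cite{AZ}. They describe the region reached by a depleted population and do not exclude other invariant sets elsewhere. Chaos here means a horseshoe. Whether strange attractors occur for a set of delays of positive measure between these windows is left open.

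\end{document}
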